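\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BG}{\mathbb G}
\newcommand{\BK}{\mathbb K}\newcommand{\BN}{\mathbb N}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}\newcommand{\CT}{\mathcal T}\newcommand{\CV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}\newcommand{\fp}{\mathfrak p}
\newcommand{\sC}{\mathsf C}\newcommand{\sff}{\mathsf f}
\newcommand{\bJ}{\mathbf J}\newcommand{\bd}{\mathbf d}
\newcommand{\oZ}{\mathring Z}
\newcommand{\Bun}{\operatorname{Bun}}\newcommand{\Vin}{\operatorname{Vin}}
\newcommand{\VinBun}{\operatorname{VinBun}}
\newcommand{\oBun}{\overline{\operatorname{Bun}}}
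\newcommand{\tBun}{\widetilde{\operatorname{Bun}}}
\newcommand{\supp}{\operatorname{supp}}\newcommand{\conv}{\operatorname{conv}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Singularities of Drinfeld compactifications]
{Rational singularities of the Vinberg and parabolic Drinfeld compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected almost simple complex group. We prove that the
Drinfeld--Lafforgue--Vinberg compactification of $\Bun_G$ is normal and Gorenstein
with rational singularities, and that the associated degeneration of $\Bun_G$ is flat
with reduced Gorenstein Du Bois fibers. We also prove that Drinfeld's compactification
$\tBun_P$ is normal with rational singularities for every parabolic subgroup $P$. It
is Gorenstein exactly when all the simple roots outside the Levi subgroup are long.
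The proof identifies the coordinate ring of a local model of the degeneration with a
Rees algebra of the ring of functions on the open zastava space.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $X$ be a smooth connected projective complex curve, let $G$ be a simply connected
almost simple group, and let $P\subset G$ be a parabolic subgroup with Levi subgroup
$M$. The geometric Langlands program uses several relative compactifications due to
Drinfeld. The stack $\Bun_P$ has two of them, $\oBun_P$ and $\tBun_P$. They agree for
$P=B$, but in general only the second one maps to $\Bun_M$, and it is the one that
defines the compactified Eisenstein series~\cite{BG}. The diagonal of $\Bun_G$ has the
\emph{Drinfeld--Lafforgue--Vinberg compactification} $\oBun_G$. It is a torus quotient
of a multiparameter degeneration $\VinBun_G$ of $\Bun_G$, built from the Vinberg
semigroup~\cite{S2}.

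These stacks are singular in general, and the topology of their singularities is
described in~\cite{BFGM,S1,S2}. The basic algebro-geometric question is whether they
are normal with rational singularities, as Schubert varieties are. For $\oBun_B$ the
answer is known. Braverman and Finkelberg proved that its local models, the zastava
spaces, are normal, have rational singularities, and are Gorenstein for simply laced
$G$~\cite{BF1,BF2}. Kato proved the normality of the spaces of quasimaps to $G/P$,
which model $\oBun_P$~\cite{Ka}. For $G=\operatorname{SL}(2)$, the local models of
$\VinBun_G$ are given by explicit equations in~\cite{S1}. To our knowledge, for general
$G$ and $P$ the normality of $\tBun_P$ and $\oBun_G$, and the flatness of the
degeneration $\VinBun_G$, have remained open.

We answer the question for $\oBun_G$ and $\tBun_P$, for all $G$ and $P$
(Theorem~\ref{main}). Both are normal with rational singularities. The first is always
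Gorenstein, and the second is Gorenstein if and only if all the simple roots outside
$M$ are long. The degeneration $\VinBun_G$ is flat, and its fibers are reduced,
Gorenstein and Du Bois.

\subsection{}
Each of these stacks has local models which are birational to the open zastava space
$\oZ^\theta$, up to a factor of affine space. A function on $\oZ^\theta$ can be written
as a Laurent polynomial in certain variables $y_p$, so it has a Newton polytope. We show
that the coordinate ring of the local model of $\VinBun_G$ is the Rees algebra of a
filtration by the size of this polytope. The local model of $\tBun_P$ is obtained by
confining the polytope to a cone (Theorem~\ref{rings}). Passing to leading terms, we
degenerate all the fibers of the Vinberg family to one and the same algebra, the
invariants of a finite group in a toric face ring. This algebra is Gorenstein and Du
Bois. Schwede's criterion then gives rational singularities for $\VinBun_G$, and
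Boutot's theorem transfers them to $\tBun_P$.

\subsection{}
Several ingredients come from earlier work. The local models are those
of~\cite{S2}, and variants of those of~\cite{BFGM}. The coordinates $x_p,y_p$ were
introduced in~\cite{FKMM}, and for computations in rank two see~\cite{BDF}. The
reduction to configurations with a single collision is used in~\cite{FR,BFN1}. We
rely on the normality of zastava~\cite{BF1}, and do not reprove it.

The space $\oZ^\theta$ is the Coulomb branch of a quiver gauge theory~\cite{BFN2,NW},
and the zastava space is its ``positive part''~\cite{BFN2}. In that language, our
description of leading terms in Section~\ref{functions} corresponds to the filtration
by coweights and the monopole operators of~\cite[\S6]{BFN1}; see also~\cite{We,Kl}.
We give direct proofs, uniform in $G$, which do not use this identification.

\section{Local models}

\subsection{Notation}
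We work over $\BC$. We fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, simple roots
$\alpha_i$ and coroots $\alpha_i^\vee$, $i\in I$, and Chevalley generators $\sff_i$ of
$\operatorname{Lie}U^-$. For $i\ne j$ we put
$n_{ij}:=-\langle\alpha_j,\alpha_i^\vee\rangle\ge0$. If $G$ is simply laced, all its
roots are called long. Let $V_i$ be the fundamental representation with highest vector
$v_i$, and let $v_i^*$ be the dual weight covector. A parabolic $P\supset B$ has
unipotent radical $U_P$ and Levi subgroup $M$, whose simple roots are indexed by
$I_M\subset I$.

All the compactifications and local models are taken with their \emph{reduced}
structure. This is necessary already for $P=B$, see~\cite[\S2.1]{BF1}. Singularities of
a stack are those of a smooth atlas. Rational singularities are by definition normal,
and they are Cohen--Macaulay.

\subsection{The compactifications}\label{defs}
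We follow~\cite{V} and~\cite[\S2]{S2}. The Vinberg semigroup $\Vin_G$ is an affine
$G\times G$-variety with an invariant map to $\BA^I$, whose coordinates we denote by
$c_i$. Its coordinate ring is spanned over $\BC[c]$ by the matrix coefficients of the
irreducible $G$-modules $V_\lambda$. There is a section $s\colon\BA^I\to\Vin_G$ such that
$s(c)$ acts on the $(\lambda-\sum\beta_i\alpha_i)$-weight space of $V_\lambda$ by
$c^\beta=\prod c_i^{\beta_i}$. The fiber over $c\in\BG_m^I$ is $Gs(c)\simeq G$.

Let $c_P$ be the point with $c_i=1$ for $i\in I_M$ and $c_i=0$ otherwise. Then $s(c_P)$
projects $V_\lambda$ onto $V_\lambda^{U_P}$. Hence the closure of $Gs(c_P)\simeq G/U_P$
is the affine closure $\overline{G/U_P}$. We treat two cases together:
\begin{align*}
&\text{(V)}& \CV&=\Vin_G,& L&=G,& \sC&=\BA^I;\\
&\text{(P)}& \CV&=\overline{G/U_P},& L&=M,& \sC&=\{c_P\}.
\end{align*}
In each case $G$ acts on $\CV$ on the left and $L$ acts on the right. Put
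$B_L:=B\cap L$, $U_L:=U\cap L$, and $\Delta_i(g):=\langle v_i^*,gv_i\rangle$. The
\emph{big cell} $\CV_\Delta$, where all the $\Delta_i$ are nonzero, is described by
\begin{equation}\label{cell}
U^-\times T\times\sC\times U_L\xrightarrow{\ \sim\ }\CV_\Delta,\qquad
(u^-,h,c,u)\mapsto u^-hs(c)u.
\end{equation}
In case (V) it is the preimage of the big cell of the wonderful compactification. In
case (P), \eqref{cell} follows from the Bruhat decomposition by taking $U_P$-invariant
functions. The \emph{nondegenerate locus} is $\CV^\circ:=G\CV_\Delta L$. In case (P) it
is $G/U_P$.

Let $\CM$ be the stack of maps $X\to G\backslash\CV/L$ which send the generic point of
$X$ to $G\backslash\CV^\circ/L$. In case (P) it is $\tBun_P$, and the maps landing in
$G\backslash\CV^\circ/L$ everywhere form $\Bun_P$. In case (V) it is $\VinBun_G$. Since
$X$ is proper, there is a morphism $v\colon\VinBun_G\to\BA^I$. It is equivariant for a
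natural action of $T$, and $\oBun_G:=\VinBun_G/T$.

\begin{thm}\label{main}
a) The stacks $\VinBun_G$ and $\oBun_G$ are normal and Gorenstein, and have rational
singularities.

b) The morphism $v$ is flat. Its scheme-theoretic fibers are reduced, Gorenstein and
Du Bois.

c) For every $P$, the stack $\tBun_P$ is normal and has rational singularities.

d) The stack $\tBun_P$ is Gorenstein if and only if $\alpha_i$ is long for every
$i\notin I_M$.
\end{thm}

In this section we reduce the theorem to a statement about affine varieties. The proof
is completed in Section~\ref{degeneration}.

\subsection{Definition of the models}\label{models}
For $\theta=\sum\theta_i\alpha_i^\vee$ with $\theta_i\in\BN$, let $\BA^\theta$ be the
space of tuples $a=(a_i(z))$ of monic polynomials of degrees $\theta_i$. We view $a$ as
an $I$-colored divisor on $\BA^1$, and put $h_a:=\prod\alpha_i^\vee(a_i)$. For a
unipotent group $N$, let $N_1$ be the kernel of $N(\BC[[z^{-1}]])\to N$. The
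\emph{local model} is the reduced scheme of quadruples
$(a,u^-,u,c)\in\BA^\theta\times U_1^-\times(U_L)_1\times\sC$ such that
$$g:=u^-h_as(c)u\in\CV(\BC[z]).$$
We denote it by $Y^\theta$ in case (V) and by $Z^\theta_P$ in case (P).

The vectors $gv_i=a_iu^-v_i$ are polynomials of degree $\theta_i$. So are the covectors
$a_iv_i^*u$, restricted to $V_i^{U_P}$ in case (P). They determine $u^-$ and $u$, so the
model is an affine variety. Its coordinate ring is generated by the $c_i$, the
coefficients of the $a_i$, and the Laurent coefficients of $F(u^-)$ and $F(u)$ for
regular functions $F$ on $U^-$ and $U_L$.

Every element of $N(\BC((z^{-1})))$ factors uniquely, in either order, into elements of
$N(\BC[z])$ and $N_1$. So the model also classifies the double cosets
$U^-(\BC[z])\,g\,U_L(\BC[z])$, where $g\in\CV(\BC[z])$ has constant image in $\sC$ and
the $\Delta_i(g)$ are monic of degrees $\theta_i$. Equivalently, it classifies the maps
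$\BA^1\to U^-\backslash\CV/B_L$ with constant image in $\sC$, on which the $\Delta_i$ cut
out a colored divisor of degree $\theta$. By~\eqref{cell}, such a map is determined by
$c$ away from the divisor. By gluing, it amounts to its restriction to the formal
neighborhood of the divisor. Thus the models \emph{factorize}: over disjoint divisors,
the model of degree $\theta+\theta'$ is the fiber product over $\sC$ of the models of
degrees $\theta$ and $\theta'$.

The variety $Z^\theta:=Z_B^\theta$ is the zastava space of based quasimaps
$\mathbb P^1\to G/B$. We put $\oZ^\theta:=Z^\theta_G$.

\begin{lem}\label{open}
The open subset of the local model where no vector $g(z)v_i$ vanishes at a point of
$\BA^1$ is isomorphic to $\oZ^\theta\times\sC$, by the map $(g,c)\mapsto gs(c)$.
\end{lem}

\proof
Since the $V_i$ are irreducible, the subset of $\CV$ where all the $gv_i$ are nonzero is
$G\CV_\Delta$. By~\eqref{cell} it is a $U_L$-torsor over $G/U\times\sC$. Unipotent
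torsors over affine schemes are trivial. So our open subset classifies a point of $\sC$
together with a map $\BA^1\to G/U$ on which the $\Delta_i$ are monic of degrees
$\theta_i$, up to $U^-(\BC[z])$. For $\CV=G$ the same description gives $\oZ^\theta$.
\qed

\medskip

In particular $\oZ^\theta\subset Z^\theta$ is the open zastava space, the smooth
irreducible variety of based maps $\mathbb P^1\to G/B$. In case (P), the subset of
Lemma~\ref{open} is the locus where $g$ lands in $G/U_P$. In case (V), it contains the
locus where $c\in\BG_m^I$.

The next statement is standard, cf.~\cite[\S3]{BFGM} and~\cite[\S6]{S2}. We recall the
argument because we use a Borel subgroup at every point of $\CM$.

\begin{prop}\label{local}
Every point of $\CM$ has a common smooth neighborhood with a point of some local model.
Conversely, every point of every local model has a common smooth neighborhood with a
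point of $\CM$. These neighborhoods are compatible with the maps to $\sC$, and in case
(P) they match $\Bun_P$ with $\oZ^\theta$.
\end{prop}

\proof
Put $H:=G\times L$ and $B_H:=B^-\times B_L$. Let $\CM'$ be the stack of maps
$X\to B^-\backslash\CV/B_L$ which land generically in the big cell. A point of $\CM'$
defines a $T$-bundle, induced from its $B^-$-bundle, and a colored divisor $D$, cut out
by the $\Delta_i$. Locally in the smooth topology we can trivialize the $T$-bundle near
$D$. We can also choose an \'etale coordinate $z$ near $D$ which separates its points.
By~\ref{models}, this identifies $\CM'$, smooth locally, with the local model of degree
$\deg D$. Every point of every model occurs in this way, with a $T$-bundle of any
prescribed degree.

The morphism $\CM'\to\CM$ is smooth at the points whose $B_H$-bundle $\mathcal F$
satisfies $H^1(X,(\mathfrak h/\mathfrak b_H)_{\mathcal F})=0$. Take a point of $\CM$, and
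a point $x\in X$ which it sends to the nondegenerate locus. By~\cite{DS}, its $H$-bundle
has a reduction $\mathcal F$ to $B_H$ with
$H^1(X,(\mathfrak h/\mathfrak b_H)_{\mathcal F}(-x))=0$. The evaluation at $x$, from the
space of reductions to $H/B_H$, is smooth at $\mathcal F$. So we can move $\mathcal F$,
keeping the vanishing, until the value at $x$ lies in the big cell. This proves the
first assertion.

Conversely, take a point of the model of degree $\theta$. By factorization and
Lemma~\ref{open}, adding a point of $\oZ^{\theta'}$ with disjoint divisor only
contributes a smooth factor. So we may assume that $\theta=4k\rho^\vee$ with $k\gg0$,
where $2\rho^\vee$ is the sum of the positive coroots. Give the $B^-$-bundle degree
$2k\rho^\vee$, so that the $B_L$-bundle has degree $-2k\rho^\vee$. Then
$(\mathfrak h/\mathfrak b_H)_{\mathcal F}$ is filtered by line bundles of large degree,
and $\CM'\to\CM$ is smooth at our point.
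\qed

\begin{lem}\label{dense}
The subset $\oZ^\theta$ is dense in $Z_P^\theta$, and $\oZ^\theta\times\BG_m^I$ is dense
in $Y^\theta$.
\end{lem}

\proof
By~\cite[\S1.3]{BG}, $\Bun_P$ is dense in $\tBun_P$. In view of
Proposition~\ref{local}, it remains to show that $v^{-1}(\BG_m^I)$ is dense in
$\VinBun_G$.

Call a point of $\VinBun_G$ defect free if it maps all of $X$ to the nondegenerate
locus. The defect free points form an open substack which is smooth over $\BA^I$,
see~\cite[\S2]{S2}. (The group $G\times G$ is transitive on the fibers of the smooth map
$\CV^\circ\to\BA^I$, so the obstructions lie in $H^2$ of a vector bundle on $X$.) It
therefore suffices to show that any point $m$ is in the closure of this substack.

Using the $T$-action we may assume that $v(m)=c_P$. The fiber of $\CV^\circ$ over $c_P$
is $(G/U_P\times U_{P^-}\backslash G)/M$. So the second $G$-bundle of $m$ has a generic
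reduction to $P^-$, and this reduction extends to all of $X$. In local trivializations
compatible with it, our section of $\Vin_G$ lies in $Gs(c_P)$ generically, and hence in
$\overline{G/U_P}$ everywhere. Thus $m$ is in the image of the natural morphism
$$\tBun_P\times_{\Bun_M}\Bun_{P^-}\to\VinBun_G.$$
Since $\Bun_{P^-}\to\Bun_M$ is smooth, $\Bun_P\times_{\Bun_M}\Bun_{P^-}$ is dense in the
source. Its image consists of defect free points.
\qed

\section{Functions on the open zastava space}\label{functions}

\subsection{Coordinates}\label{coord}
We fix $\theta$ and put $\CA:=\BC[\oZ^\theta]$. Let $\Omega$ be a set with $\theta_i$
elements of each color $i\in I$. We write $i(p)$ for the color of $p\in\Omega$, and
$p\sim q$ if $i(p)=i(q)$. For $p\not\sim q$ we put $n_{pq}:=n_{i(p)i(q)}$. Let $\fS$ be
the group of color preserving permutations of $\Omega$. Let $S:=\BC[x_p:p\in\Omega]$,
with fraction field $\BK$. Writing $a_i=\prod_{i(p)=i}(z-x_p)$, we get
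$\BC[\BA^\theta]=S^\fS$.

Let $b_i(z)$ be the coefficient of $\sff_iv_i$ in $gv_i$, and put
$y_p:=b_{i(p)}(x_p)$. This value can be computed from any representative $g$ of the
double coset. The fraction $b_i/a_i$ is the image of $u^-$ under a homomorphism
$U^-\to\BG_a$. So the factorization isomorphisms add these fractions, and hence multiply
each $y_p$ by a function of the $x$'s which is invertible on the locus of disjoint
divisors. For $\theta=\alpha_i^\vee$ we have $u^-=\exp(y\sff_i/(z-x))$, and $\oZ^\theta$
is given by $y\ne0$. Therefore, over the locus where all the $x_p$ are distinct, the
$y_p$ identify the fibers of $Z^\theta$ and $\oZ^\theta$ with $\BA^\Omega$ and
$\BG_m^\Omega$.

Thus any $f\in\CA$ has a unique $\fS$-invariant expansion
$$f=\sum_{\mu\in\BZ^\Omega}f_\mu y^\mu,\qquad f_\mu\in\BK.$$
We put $\supp f:=\{\mu:f_\mu\ne0\}$ and
$\CA^+:=\{f\in\CA:\supp f\subset\BN^\Omega\}$. The conjugation action of $T$ gives a
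grading $\CA^+=\bigoplus_{\beta\in\BN^I}\CA^+_\beta$, in which $y^\mu$ has degree
$\beta_i=\sum_{i(p)=i}\mu_p$.

The transposition anti-automorphism of $G$ fixes $T$ and exchanges $U$ with $U^-$. It
induces an involution $\tau$ of $\oZ^\theta$ over $\BA^\theta$. We put
$\bar y_p:=\tau(y_p)$ and $\CA^-_\beta:=\tau(\CA^+_\beta)$. The $2\times2$ block of $g$
corresponding to the vectors $v_i,\sff_iv_i$ has entry $a_i$ in the corner, and
off-diagonal entries $b_i,\tau(b_i)$. Its determinant is that of the block of $h_a$,
namely $\prod_{j\ne i}a_j^{n_{ji}}$. Evaluating at $x_p$, we get
\begin{equation}\label{ybar}
y_p\bar y_p=-\prod_{q\not\sim p}(x_p-x_q)^{n_{qp}}.
\end{equation}

\begin{lem}\label{plus}
We have $\BC[Z^\theta]=\CA^+$.
\end{lem}

\proof
A function $f\in\CA$ lies in $\CA^+$ if and only if it is regular on the part of
$Z^\theta$ where the $x_p$ are distinct. The boundary $Z^\theta\setminus\oZ^\theta$ is
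the union of the images of the irreducible varieties
$Z^{\theta-\alpha_i^\vee}\times\BA^1$, each of which dominates $\BA^\theta$. So any
$f\in\CA^+$ is regular outside a subset of codimension at least two. Finally,
$Z^\theta$ is normal by~\cite[Theorem~1.2]{BF1}.
\qed

\subsection{Examples}\label{ex}
For $p\not\sim q$ and $\mu\in\BZ^\Omega$ we put
$$e_{pq}(\mu):=\min(n_{qp}\mu_p,\ n_{pq}\mu_q).$$
We compute $\CA$ when $\Omega=\{p,q\}$. We write $\delta:=x_p-x_q$.

\subsubsection{One color}\label{one}
Let $\theta=2\alpha_i^\vee$. Then $u^-$ fixes $v_j$ for $j\ne i$, so it lies in the root
subgroup of $-\alpha_i$. Thus $\oZ^\theta$ is the space of coprime pairs $(a_i,b_i)$ with
$\deg b_i\le1$, and
$$\CA\otimes_{S^\fS}S=S[y_p^{\pm1},\,y_q^{\pm1},\,(y_p-y_q)/\delta].$$

\subsubsection{Two colors}\label{two}
Let $\theta=\alpha_i^\vee+\alpha_j^\vee$, with $i=i(p)\ne j=i(q)$. We claim that
\begin{equation}\label{rank2}
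\CA=\bigoplus_{\mu\in\BZ^\Omega}\delta^{-e_{pq}(\mu)}S\,y^\mu.
\end{equation}

Let $g_p$ be the matrix
$\bigl(\begin{smallmatrix}z-x_p&-\kappa_p^{-1}\\ \kappa_p&0\end{smallmatrix}\bigr)$ in the
root $\operatorname{SL}(2)$ of $\alpha_i$, and define $g_q$ likewise. The product
$g_pg_q$ defines a morphism $\BA^2\times\BG_m^2\to\oZ^\theta$. The vector $\sff_jv_j$ is
a highest vector of weight $n_{ij}$ for the first $\operatorname{SL}(2)$. Hence the
pullbacks of $y_p$ and $y_q$ are $\kappa_p$ and $\kappa_q(x_q-x_p)^{n_{ij}}$. So for
$f\in\CA$ we have $\delta^{n_{ij}\mu_q}f_\mu\in S$. Using $g_qg_p$, we also get
$\delta^{n_{ji}\mu_p}f_\mu\in S$. This proves the inclusion $\subset$ in~\eqref{rank2}.

If $n_{ij}=0$, the opposite inclusion follows from~\eqref{ybar}. Otherwise we may assume
that $n_{ji}=1$ and $n_{ij}=N\ge1$. The right hand side of~\eqref{rank2} is then
generated over $S$ by $y_p$, $\bar y_p=-\delta/y_p$, and $r^{\pm1}$, where
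$r:=y_p^Ny_q/\delta^N$. By~\eqref{ybar}, $\tau(r)=\pm r^{-1}$. So it suffices to show that
$r\in\CA$.

We have $gv_j=(z-x_q)v_j+w$ for a constant vector $w$, whose coordinates are regular
functions on $\oZ^\theta$. Suppose $\delta\ne0$. Near $z=x_q$ we can write
$u^-=k(z)\exp(y_q\sff_j/(z-x_q))$, where $k(z)\in U^-$ is regular at $x_q$. The
$\sff_i$-coordinate of $k(z)$ equals that of $u^-$, which is $y_p/(z-x_p)$. Taking the
residue of $u^-v_j$ at $x_q$, we get $w=y_qk(x_q)\sff_jv_j$. Hence the coefficient in $w$
of the nonzero vector $\sff_i^N\sff_jv_j$ is $\pm r/N!$. This proves~\eqref{rank2}.

\begin{lem}\label{codim}
For a prime ideal $\fp\subset S$ of height one, put
$\CA_\fp:=\CA\otimes_{S^\fS}S_\fp\subset\BK[y^{\pm1}]$. An $\fS$-invariant element of
$\BK[y^{\pm1}]$ lies in $\CA$ if and only if it lies in every $\CA_\fp$. Moreover:

a) if $\fp=(x_p-x_q)$ and $p\sim q$, then
$\CA_\fp=S_\fp[y^{\pm1},(y_p-y_q)/(x_p-x_q)]$;

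b) if $\fp=(x_p-x_q)$ and $p\not\sim q$, then
$\CA_\fp=\bigoplus_\mu(x_p-x_q)^{-e_{pq}(\mu)}S_\fp\,y^\mu$;

c) otherwise, $\CA_\fp=S_\fp[y^{\pm1}]$.
\end{lem}

\proof
The morphism $\oZ^\theta\to\BA^\theta$ has smooth source and equidimensional fibers, so
it is flat; see~\cite[\S6]{BFGM} and~\cite[Lemma~2.7]{BFN2}. Thus
$\CA\otimes_{S^\fS}S$ is a flat $S$-module, and so it is the intersection of its
localizations at the primes of height one. Its subring of $\fS$-invariants is $\CA$.

The formulas follow from~\ref{ex} by factorization, which rescales the $y$'s by units of
$S_\fp$. In a), the units for $y_p$ and $y_q$ are the values of one polynomial at $x_p$
and $x_q$. They are congruent modulo $\fp$, so the ring is unchanged.
\qed

\subsection{Leading terms}\label{lead}
We fix a total order on $I$, and write $p<q$ if $i(p)<i(q)$. Let $\mathcal L$ be the
following $\fS$-stable collection of linear forms on $\mathbb R^\Omega$:
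$$\mu_p;\qquad\mu_p-\mu_q\quad(p\sim q);\qquad n_{qp}\mu_p-n_{pq}\mu_q\quad(p<q).$$
Then $\|\mu\|:=\sum_{\ell\in\mathcal L}|\ell(\mu)|$ is an $\fS$-invariant norm, with
integer values on $\BZ^\Omega$. We call $\lambda$ and $\mu$ \emph{aligned} if no
$\ell\in\mathcal L$ takes values of opposite signs on them. Equivalently,
$\|\lambda+\mu\|=\|\lambda\|+\|\mu\|$. Aligned vectors lie in a common closed chamber of
$\fS$, so distinct points of an $\fS$-orbit are never aligned. It follows that
\begin{equation}\label{strict}
\|\mu\|<\|\lambda\|\qquad\text{for }\mu\in\conv(\fS\lambda)\setminus\fS\lambda.
\end{equation}
Recall also that for $\lambda,\mu$ in a common closed chamber we have
\begin{equation}\label{mink}
\conv(\fS\lambda)+\conv(\fS\mu)=\conv(\fS(\lambda+\mu)).
\end{equation}
The vertex $\lambda+\mu$ is a sum of points of the two summands in only one way.

For $\lambda\in\BZ^\Omega$, with stabilizer $\fS_\lambda$, we define
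$$E_\lambda:=\prod_{p\sim q,\ \lambda_p>\lambda_q}(x_p-x_q)^{-(\lambda_p-\lambda_q)}
\prod_{p<q}(x_p-x_q)^{-e_{pq}(\lambda)}.$$
Clearly $w(E_\lambda)=E_{w\lambda}$ for $w\in\fS$. The exponents are additive on aligned
pairs. Using~\eqref{ybar} as well, we obtain
\begin{equation}\label{E}
E_\lambda E_\mu=E_{\lambda+\mu}\ \text{ for aligned }\lambda,\mu,\qquad
\tau(E_\lambda y^\lambda)=\pm E_{-\lambda}y^{-\lambda}.
\end{equation}

\begin{prop}\label{upper}
Let $f\in\CA$, and let $\lambda$ be an element of maximal norm in $\supp f$. Then
$f_\lambda\in S^{\fS_\lambda}E_\lambda$.
\end{prop}

\proof
The quotient $f_\lambda/E_\lambda$ is $\fS_\lambda$-invariant, so we only have to show
that it lies in every $S_\fp$. In cases b) and c) of Lemma~\ref{codim} this is immediate.

Let $\fp=(\delta)$, where $\delta=x_p-x_q$ and $p\sim q$. Put
$k:=|\lambda_p-\lambda_q|$ and $t:=y_p/y_q$. The ring $\CA_\fp$ is graded by the quotient
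of $\BZ^\Omega$ by the exponent of $t$. The homogeneous component of $f$ which contains
$y^\lambda$ is supported on a line. By~\eqref{strict} and the maximality of
$\|\lambda\|$, its support lies in the segment joining $\lambda$ to its image under the
transposition of $p$ and $q$. So this component is a monomial in the $y$'s times a
polynomial $\phi(t)$ of degree $k$, and $\phi\in S_\fp[t^{\pm1},(t-1)/\delta]$.

Substitute $t=1+\delta t'$. By the Gauss lemma,
$$\phi\in\BK[t']\cap S_\fp[t',(1+\delta t')^{-1}]=S_\fp[t'].$$
Hence the coefficients of $\phi$ as a polynomial in $t$ lie in $\delta^{-k}S_\fp$. One of
them is $f_\lambda$.
\qed

\begin{prop}\label{lower}
Let $\lambda\in\BN^\Omega$ and $\psi\in S^{\fS_\lambda}$. There exists $f\in\CA^+$ such
that $\supp f\subset\conv(\fS\lambda)$ and $f_\lambda=\psi E_\lambda$.
\end{prop}

\proof
For $m\ge1$ put $J_m^\lambda:=\{p:\lambda_p\ge m\}$. Consider all the sequences
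$\bJ=(J_1,J_2,\ldots)$ of subsets of $\Omega$ such that each $J_m$ lies in the
$\fS$-orbit of $J_m^\lambda$. They need not be nested, and there are finitely many of
them. Call a function $\Psi(\bJ)$ \emph{tautological} if it is a polynomial, with
coefficients in $S^\fS$, in the power sums $\sum_{p\in J_m,\,i(p)=i}x_p^k$. The algebra
$S^{\fS_\lambda}$ is generated by the power sums over the level sets of $\lambda$ in each
color. So $\psi=\Psi(\bJ^\lambda)$ for some tautological $\Psi$.

For $J,J'\subset\Omega$ put
$$\eta(J):=\frac{\prod_{p\in J}y_p}{\prod_{p\in J,\ q\notin J,\ q\sim p}(x_p-x_q)},\qquad
\Res_{ij}(J,J'):=\prod_{\substack{p\in J,\ i(p)=i\\ q\in J',\ i(q)=j}}(x_p-x_q).$$
We define an $\fS$-invariant element of $\BK[y]$ by
\begin{equation}\label{formula}
f:=\sum_{\bJ}\Psi(\bJ)\prod_{m\ge1}\eta(J_m)
\prod_{\substack{i<j\\ n_{ij}\ne0}}\ \prod_{t\ge1}
\Res_{ij}\bigl(J_{\lceil t/n_{ji}\rceil},J_{\lceil t/n_{ij}\rceil}\bigr)^{-1}.
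\end{equation}

The term indexed by $\bJ$ is a multiple of $y^\mu$, where $\mu_p=\#\{m:p\in J_m\}$.
By~\eqref{mink}, $\mu\in\conv(\fS\lambda)$, and $\mu=\lambda$ only for $\bJ=\bJ^\lambda$.
For $p<q$ with $n_{pq}\ne0$, the last product in this term has a pole along $x_p=x_q$ of
order
$$\#\{t\ge1:\ p\in J_{\lceil t/n_{qp}\rceil}\ \text{ and }\ q\in J_{\lceil t/n_{pq}\rceil}\}.$$
The first condition holds for exactly $n_{qp}\mu_p$ values of $t$, and the second for
exactly $n_{pq}\mu_q$ values. So the order is at most $e_{pq}(\mu)$. For
$\bJ=\bJ^\lambda$ both sets of values are initial segments, and equality holds. It
follows that $f_\lambda=\psi E_\lambda$, and that $f\in\CA_\fp$ for the primes of
Lemma~\ref{codim}.b).

It remains to treat the other primes. The function
$\Res_{ij}(\Omega,\Omega)/\Res_{ij}(J_m,J_{m'})$ is tautological, and the element
$\Res_{ij}(\Omega,\Omega)\in S^\fS$ is invertible at these primes. So, up to a factor
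invertible at these primes, $f$ is an $S^\fS$-linear combination of products of sums
$$\sum_{J\in\fS J_m^\lambda}\Phi(J)\,\eta(J),$$
where $\Phi(J)$ is a monomial in the power sums over $J$. Substitute
$y_p=b_{i(p)}(x_p)$ in such a sum. The result is a polynomial in the coefficients of the
$b_i$. Its coefficients are $\fS$-invariant rational functions of the $x$'s, with at most
simple poles along the hyperplanes $x_p=x_q$, $p\sim q$, and no other poles. Such
functions are polynomials. Hence the sum lies in $\CA$, and Lemma~\ref{codim} gives
$f\in\CA$.
\qed

\medskip

We define $\varphi\colon\mathbb R^\Omega\to\mathbb R^I$ by
$$\varphi_i(\mu):=\sum_{i(p)=i}\max(-\mu_p,0).$$
Each $\varphi_i$ is $\fS$-invariant, convex and subadditive, and is additive on aligned
pairs. For subspaces of $\CA$, a product denotes the span of the products of their
elements.

\begin{cor}\label{span}
For any $\lambda\in\BZ^\Omega$ and $\psi\in S^{\fS_\lambda}$ there is an element
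$m_{\lambda,\psi}\in\CA^+\cdot\CA^-_{\varphi(\lambda)}$ with support in
$\conv(\fS\lambda)$, whose coefficient of $y^\lambda$ is $\psi E_\lambda$. Every
$f\in\CA$ is a finite sum of elements $m_{\lambda,\psi}$ with
$\lambda\in\conv(\supp f)$.
\end{cor}

\proof
Write $\lambda=\lambda^+-\lambda^-$, where $\lambda^\pm_p=\max(\pm\lambda_p,0)$. The
vectors $\lambda^+$ and $-\lambda^-$ are aligned, because $\max(\cdot,0)$ and
$\min(\cdot,0)$ are nondecreasing and commute with multiplication by positive numbers.
The level sets of $\lambda$ in each color are those of $\lambda^+$ with nonzero value,
those of $\lambda^-$ with nonzero value, and the complement of their union. So
$S^{\fS_\lambda}=S^{\fS_{\lambda^+}}\cdot S^{\fS_{\lambda^-}}$, and we may assume that
$\psi=\psi^+\psi^-$.

Let $f^\pm$ be given by Proposition~\ref{lower} for $(\lambda^\pm,\psi^\pm)$. Then
$f^-\in\CA^+_{\varphi(\lambda)}$. By~\eqref{mink} and~\eqref{E}, one of the two elements
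$\pm f^+\tau(f^-)$ has the required properties.

Now let $f\in\CA$. By Proposition~\ref{upper}, we can cancel the terms of maximal norm by
subtracting one element $m_{\lambda,\psi}$ for each $\fS$-orbit among them.
By~\eqref{strict} the maximal norm drops. The support stays in the $\fS$-stable convex
set $\conv(\supp f)$. We conclude by induction.
\qed

\section{Rees algebra and toric degeneration}\label{degeneration}

\subsection{Coordinate rings of the local models}
For $n\in\BN^I$, let $F_n\CA$ consist of the functions $f$ such that $\varphi(\mu)\le n$
coordinatewise for all $\mu\in\supp f$. This is a multiplicative filtration. We put
\begin{gather*}
\CR:=\bigoplus_{n\in\BN^I}c^nF_n\CA\subset\CA[c],\\
\CA_P:=\{f\in\CA:\ \mu_p\ge0\text{ whenever }\mu\in\supp f\text{ and }i(p)\notin I_M\}.
\end{gather*}

\begin{thm}\label{rings}
We have $\BC[Y^\theta]=\CR$ and $\BC[Z_P^\theta]=\CA_P$.
\end{thm}

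\proof
By Lemma~\ref{dense}, the two coordinate rings embed into $\CA[c^{\pm1}]$ and $\CA$
respectively. We compute the images of the generators listed in~\ref{models}. By
Lemma~\ref{plus}, the coefficients of the $a_i$ and of the series $F(u^-)$ generate
$\CA^+$. Applying $\tau$, we see that the coefficients of the $a_i$ and of the series
$F(u)$, $F\in\BC[U]$, generate $\bigoplus_\beta\CA^-_\beta$. If
$F(tut^{-1})=\prod\alpha_i(t)^{\beta_i}F(u)$ for $t\in T$, then the coefficients of
$F(u)$ lie in $\CA^-_\beta$.

For invertible $c$, the embedding of Lemma~\ref{open} sends $u^-h_au$ to
$u^-h_as(c)\cdot tut^{-1}$, where $\alpha_i(t)=c_i$. So $\BC[Y^\theta]$ is generated by
the $c_i$, the ring $\CA^+$, and the spaces $c^\beta\CA^-_\beta$. All of these lie in
$\CR$. Conversely, let $f\in F_n\CA$. By Corollary~\ref{span} and the convexity of
$\varphi$, it is a sum of elements $m_{\lambda,\psi}$ with $\varphi(\lambda)\le n$. For
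these,
$$c^nm_{\lambda,\psi}\in c^{n-\varphi(\lambda)}\cdot\CA^+\cdot
c^{\varphi(\lambda)}\CA^-_{\varphi(\lambda)}\subset\BC[Y^\theta].$$

In case (P), the embedding of Lemma~\ref{open} replaces $u$ by its image in $U/U_P=U_M$.
The functions on $U_M$ are spanned by the functions on $U$ whose weight $\beta$ is
supported on $I_M$. So $\BC[Z_P^\theta]$ is generated by $\CA^+$ and the spaces
$\CA^-_\beta$ for such $\beta$. These lie in $\CA_P$, and they generate it by
Corollary~\ref{span}.
\qed

\subsection{Recollections}\label{facts}
We use the following results about schemes of finite type over $\BC$. Du Bois schemes
are reduced.

(i) A reduced union of orbit closures in a normal toric variety is Du Bois. This is a
special case of~\cite[Theorem~1.4]{KK}. The quotient of an affine Du Bois scheme by a
finite group is Du Bois~\cite[\S2]{Ko}.

(ii) If a Cartier divisor $H\subset Y$ is Du Bois, then $Y$ is Du Bois in a neighborhood
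of $H$~\cite{KS}.

(iii) If $Y$ is reduced, a Cartier divisor $H\subset Y$ is Du Bois, and $Y\setminus H$ is
smooth, then $Y$ has rational singularities~\cite[Theorem~5.1]{Sch}.

(iv) The categorical quotient of an affine variety with rational singularities by a
reductive group has rational singularities~\cite{Bo}.

(v) A normal affine semigroup ring is Cohen--Macaulay. Its canonical module is spanned
by the interior monomials, multiplied by the invariant volume form of the
torus~\cite[Theorem~6.3.5]{BH}.

\begin{lem}\label{lift}
Let $R$ be an algebra with an exhaustive increasing filtration $(R_{\le m})_{m\in\BN}$
such that $\gr R$ is finitely generated. If $\gr R$ is Gorenstein, or Du Bois, then so is
$R$.
\end{lem}

\proof
The algebra $\widetilde R:=\bigoplus R_{\le m}t^m$ is finitely generated and $\BN$-graded.
We have $\widetilde R/t=\gr R$ and $\widetilde R[t^{-1}]=R[t^{\pm1}]$. The locus where
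$\widetilde R$ fails to have the property is closed and $\BG_m$-stable. It misses the
divisor $t=0$; in the Du Bois case this is~\ref{facts}(ii). But every nonempty closed
$\BG_m$-stable subset meets the zero set of $\widetilde R_{>0}$, which is contained in this
divisor. So $R[t^{\pm1}]$ has the property, and hence so does $R$.
\qed

\subsection{A toric face ring}
Let $\CT$ be the semigroup ring of
$\{(\lambda,m)\in\BZ^\Omega\times\BZ:\ m\ge\|\lambda\|\}$, and let $t\in\CT$ be the
monomial $(0,1)$. The ring $\CT$ is normal, and its interior monomials span the ideal
$(t)$. The monomials $\xi^\lambda:=(\lambda,\|\lambda\|)$ form a basis of $\CT/t$. In this
quotient $\xi^\lambda\xi^\mu=\xi^{\lambda+\mu}$ if $\lambda$ and $\mu$ are aligned, and
$\xi^\lambda\xi^\mu=0$ otherwise. We put
$$\CB:=(S\otimes\CT/t)^\fS.$$

\begin{lem}\label{B}
The algebra $\CB$ is Gorenstein. The algebras $\CB$ and $\CB[c]/(\prod_ic_i)$ are Du Bois.
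\end{lem}

\proof
By~\ref{facts}(v), $S\otimes\CT$ is Cohen--Macaulay. Its canonical module is freely
generated by $dt\wedge\bigwedge_p(dx_p\wedge d\log\zeta_p)$, where the $\zeta_p$ are the
standard characters of $\BG_m^\Omega$. This generator is $\fS$-invariant. The ring of
invariants $(S\otimes\CT)^\fS$ is Cohen--Macaulay, and its canonical module consists of
the invariants in that of $S\otimes\CT$. So it is Gorenstein, and so is its quotient $\CB$
by the nonzerodivisor $t$.

The ideals $(t)\subset S\otimes\CT$ and $(t,\prod c_i)\subset S\otimes\CT[c]$ are radical
monomial ideals. So the second assertion follows from~\ref{facts}(i).
\qed

\begin{prop}\label{gr}
Let $\CR_{\le m}\subset\CR$ consist of the elements involving only the $y^\mu$ with
$\|\mu\|\le m$. Then $\gr\CR\simeq\CB[c]$ as $\BC[c]$-algebras.
\end{prop}

\proof
Put $\tilde\xi^\lambda:=c^{\varphi(\lambda)}E_\lambda y^\lambda$. By
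Proposition~\ref{upper}, taking the terms of norm $m$ defines an embedding
$$\CR_{\le m}/\CR_{\le m-1}\hookrightarrow
\Bigl(\bigoplus_{\|\lambda\|=m}S[c]\,\tilde\xi^\lambda\Bigr)^{\fS}.$$
It is surjective: $c^{\varphi(\lambda)}m_{\lambda,\psi}$ lies in $\CR$, and
by~\eqref{strict} its terms of maximal norm are the $\fS$-conjugates of
$\psi\tilde\xi^\lambda$.

If $\lambda$ and $\mu$ are aligned, then
$\tilde\xi^\lambda\tilde\xi^\mu=\tilde\xi^{\lambda+\mu}$ by~\eqref{E} and the additivity
of $\varphi$. Otherwise the product has norm less than $\|\lambda\|+\|\mu\|$. So
$\tilde\xi^\lambda\mapsto\xi^\lambda$ induces the required isomorphism.
\qed

\subsection{Proof of Theorem~\ref{main}.a),b)}
By Proposition~\ref{local} and Theorem~\ref{rings}, it suffices to prove the
corresponding statements for the $\BC[c]$-algebra $\CR$. By Proposition~\ref{gr}, the
graded pieces of $\CR$ are free $\BC[c]$-modules. Hence $\CR$ is free over $\BC[c]$, and
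for every ideal $\mathfrak a\subset\BC[c]$ we have
$$\gr(\CR/\mathfrak a\CR)\simeq\CB\otimes\BC[c]/\mathfrak a.$$
We apply Lemmas~\ref{lift} and~\ref{B} three times. Taking $\mathfrak a$ maximal, we see
that all the fibers are Gorenstein and Du Bois, and in particular reduced. This proves
b). Taking $\mathfrak a=0$, we see that $\CR$ is Gorenstein. Taking
$\mathfrak a=(\prod c_i)$, we see that the Cartier divisor $\prod c_i=0$ in $Y^\theta$ is
Du Bois. Its complement $\oZ^\theta\times\BG_m^I$ is smooth, so $Y^\theta$ has rational
singularities by~\ref{facts}(iii). This proves a) for $\VinBun_G$, and therefore for its
quotient stack $\oBun_G$. \qed

\subsection{Proof of Theorem~\ref{main}.c)}
The ring $\CR[c_j^{-1}:j\in I_M]$ has rational singularities. It is $\BZ^I$-graded by the
degree in $c$. Its part of degree zero is the union of the $F_n\CA$ with $n$ supported on
$I_M$, that is, $\CA_P$. So by Theorem~\ref{rings}, $Z_P^\theta$ is the categorical
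quotient of an affine open subset of $Y^\theta$ by a torus. It has rational singularities
by~\ref{facts}(iv), and we apply Proposition~\ref{local}. \qed

\subsection{Proof of Theorem~\ref{main}.d)}
Put $d_i:=1$ if $\alpha_i$ is long. If $\alpha_i$ is short, let $d_i\in\{2,3\}$ be the
ratio of the squared lengths of the long and short roots. Then $n_{ji}d_i=n_{ij}d_j$. The
vector $\bd:=(d_{i(p)})_{p\in\Omega}$ is $\fS$-invariant, and
$e_{pq}(-\bd)=-e_{pq}(\bd)$. By Corollary~\ref{span}, both $E_\bd y^\bd$ and its inverse
$E_{-\bd}y^{-\bd}$ lie in $\CA$.

The invariant form $\omega:=\bigwedge_p(dx_p\wedge dy_p/y_p)$ is regular and nowhere zero
on $\oZ^\theta$, cf.~\cite{FKMM}. Indeed, it is compatible with factorization, so it
suffices to check this in the examples~\ref{ex}. In~\ref{one}, $y_py_q\omega$ is, up to
sign, the standard volume form in the coefficients of $a_i,b_i$. In~\ref{two}, for
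$n_{ij}\ne0$, we have $\omega=\pm dx_p\wedge dy_p\wedge d\bar y_p\wedge dr/r$, and
$x_p,y_p,\bar y_p,r$ identify $\oZ^\theta$ with $\BA^3\times\BG_m$. The case $n_{ij}=0$ is
clear.

For $i\notin I_M$ with $\theta_i>0$, let $\partial_i\subset Z_P^\theta$ be the prime
divisor given, where the $x$'s are distinct, by $\prod_{i(p)=i}y_p=0$. By definition,
$\CA_P$ consists of the functions on $\oZ^\theta$ which are regular along all the
$\partial_i$. As $Z_P^\theta$ is normal and affine, the complement of $\oZ^\theta$ contains
no other prime divisors. Hence
$$\operatorname{div}\omega=-\sum\partial_i,\qquad
\operatorname{div}(E_\bd y^\bd)=\sum d_i\partial_i.$$
If $d_i=1$ for all $i\notin I_M$, the canonical class is trivial. Since $Z_P^\theta$ is
Cohen--Macaulay, it is then Gorenstein for every $\theta$.

Conversely, suppose that $d_{i_0}>1$ for some $i_0\notin I_M$. Take
$\theta=\sum_{i\in I}\alpha_i^\vee$, so that $\Omega=I$ and $\fS$ is trivial. The Dynkin
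diagram is a tree, so $x_{i_0}$ and the differences $x_i-x_j$ along its edges are free
generators of $S$. By Corollary~\ref{span} and Lemma~\ref{codim}, $\CA_P$ is the direct
sum of the modules $SE_\mu y^\mu$ with $\mu_i\ge0$ for $i\notin I_M$. Thus $Z_P^\theta$ is
the product of $\BA^1$ and an affine toric variety. Let $k_{ij}=k_{ji}$ denote the
exponent of $x_i-x_j$ for an edge $\{i,j\}$. The cone of monomials is given by
$$\mu_i\ge0\quad(i\notin I_M),\qquad
k_{ij}+n_{ji}\mu_i\ge0\quad((i,j)\text{ an ordered pair of adjacent vertices}).$$
These linear forms are primitive. Each of them defines a facet, because it can be made
zero while all the others stay positive. By~\ref{facts}(v), if the variety is Gorenstein,
then there is a lattice point at which all of them equal $1$. At such a point
$n_{ji}\mu_i=n_{ij}\mu_j$ for every edge. Since some $d_i$ equals $1$, it follows that
$\mu\in\BZ\bd$. This contradicts $\mu_{i_0}=1$. So $Z^\theta_P$ is not Gorenstein, and by
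the second assertion of Proposition~\ref{local} neither is $\tBun_P$. \qed

\subsection{An example}
Let $G=\operatorname{Sp}(4)$, with short simple root $\alpha_1$ and long simple root
$\alpha_2$. Let $P$ be the stabilizer of a line, so that $I_M=\{2\}$, and let
$\theta=\alpha_1^\vee+\alpha_2^\vee$. The three linear forms above are $\mu_1$,
$k+\mu_1$ and $k+2\mu_2$. They identify the lattice of monomials with the triples of
integers having even sum. Hence
$$Z_P^\theta\simeq\BA^1\times(\BA^3/\{\pm1\}).$$
So $\tBun_P$ has the singularity of the cone over the Veronese surface, which is rational
but not Gorenstein.

\end{document}
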